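\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{Im}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
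\newcommand{\cQ}{\mathcal Q}
\newcommand{\LL}{\mathbf L}
\newcommand{\dt}{\otimes^{\mathbf L}}
\newcommand{\Fbar}{\overline{\mathbb F}_p}

\begin{document}

\title[Ample normal bundles in positive characteristic]{Hartshorne's Conjecture on Ample Normal Bundles in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in positive characteristic two subvarieties of a smooth projective variety with ample normal bundles meet as soon as their dimensions add up to that of the ambient variety, as conjectured by Hartshorne. The proof estimates the local duality pairing between the two subvarieties by means of divided powers on a $p$-adic thickening. Applications to connectedness, fundamental groups and formal functions are given.
\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a standard graded domain over an algebraically closed field $K$, and let $P$ and $Q$ be graded ideals which define disjoint closed subschemes $Y$ and $Z$ of $X=\Proj R$. The two irrelevant ideals of a standard bigraded algebra are of this kind, and for them Herzog and Rahimi \cite{HR} express the Matlis dual of $H^*_Q(-)$ in terms of $H^*_P(-)$. Their proof rests on the case of a polynomial ring, where the local cohomology modules supported in $P$ and in $Q$ are dual to each other. There $Y$ and $Z$ are linear spaces, and $\codim Y+\codim Z=\dim X+1$. The pairing behind this duality exists for any two disjoint subschemes. We use it to show that the sum of the codimensions can never be smaller than in the linear case if $Y$ and $Z$ have ample normal bundles.

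For smooth $X$, $Y$ and $Z$ this was conjectured by Hartshorne in 1970 \cite[Chapter III, Conjecture 4.5]{H3}. We prove the conjecture in positive characteristic, in a stronger form. By a {\em local complete intersection of codimension $r$} in a projective variety $X$ we mean a nonempty closed subscheme which lies in the smooth locus of $X$ and is locally defined by a regular sequence of length $r$.

\medskip
\noindent{\bf Theorem.} {\em Let $X$ be a projective variety over an algebraically closed field of characteristic $p>0$, and let $Y_1,\dots,Y_m$ be local complete intersections in $X$ of codimensions $r_1,\dots,r_m$ with ample normal bundles. Let $f\colon V\to X$ be a morphism from a projective variety such that
\[
\dim f(V)\geq r_1+\dots+r_m,
\]
and for each $i$ let $C_i$ be a connected component of $f^{-1}(Y_i)$. Then $C_1\cap\dots\cap C_m\neq\emptyset$.}
\medskip

The case $V=X$ and $m=2$ contains Hartshorne's conjecture:
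\[
\dim Y+\dim Z\geq \dim X\quad\Longrightarrow\quad Y\cap Z\neq\emptyset .
\]
The case $Y_1=Y_2=Y$ is a connectedness theorem: $f^{-1}(Y)$ has at most one connected component if $\dim f(V)\geq 2\codim Y$. Linear spaces show that the bound in the theorem is optimal. The same statements in characteristic zero follow formally, see Corollary \ref{zero}. There is no such passage in the other direction, since the varieties need not lift.

The conjecture was proved for homogeneous $X$ by L\"ubke \cite{Lu} and by Fulton and Lazarsfeld \cite{FL}. Over the complex numbers further ambient varieties were treated in \cite{Ba}, \cite{BDM}, \cite{BPS} and \cite{P1}, mostly under the assumption that a normal bundle is Griffiths positive; see \cite{P1} for a survey. These proofs move cycles in $X$ or use the convexity of $X\setminus Y$. Neither is available in general: no multiple of $Y$ need move \cite{FL}, and $X\setminus Y$ need not have the expected convexity \cite{LW}. Ottem \cite{O} and Halic \cite{Ha} obtain intersection and connectedness results in characteristic zero from an additional, global bound on the cohomological dimension of $X\setminus Y$.

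Our argument runs as follows. On a curve through a point of $Y$ and a point of $Z$ the duality pairing is a residue pairing, and it has large rank. If the curve is a complete intersection, then its Koszul complex bounds this rank in terms of local cohomology along $Y$ and $Z$ in degrees above the codimensions. In characteristic zero these groups are finite-dimensional, by a theorem of Hartshorne \cite{H2}; Peternell \cite{P2} used finiteness of this kind to show that a curve with ample normal bundle meets every nef hypersurface. In characteristic $p$ the finiteness fails, see Remark \ref{failure}. The reason is that ampleness of the normal bundle $N$ controls the symmetric powers of $N$, whereas local cohomology is built from its divided powers.

We therefore replace the infinitesimal neighbourhoods of $Y$ and $Z$ by divided power envelopes of their Frobenius thickenings. This restores the upper bound, but it multiplies the residue pairing by factorials, which vanish modulo $p$. So we work modulo $p^a$, on a thickening of the ambient variety which is flat only at the generic point. Such a thickening always exists, and its defects disappear in a limit over the powers of Frobenius. Two of the tools are known: the control of Frobenius pull-backs by regularity is due to Arapura \cite{A}, and the filtration in Lemma \ref{envelope} is the conjugate filtration of crystalline theory, see \cite{Bh}.

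In Section 2 we derive a height inequality for graded ideals and the connectedness theorem, see Corollaries \ref{height} and \ref{connected}. We also show that for $2\dim Y\geq\dim X$ the fundamental group of $Y$ maps onto that of $X$, and every formal rational function along $Y$ is rational, see Corollary \ref{formal}.

\section{Proof of the intersection theorem}

Varieties are integral. We write $S^k$ and $\Gamma^k$ for the symmetric and divided powers of a vector bundle, so that $(\Gamma^kN^*)^*=S^kN$. If $N$ is an ample bundle on a projective scheme and $\cF$ is coherent, then $H^i(\cF\otimes S^kN)=0$ for $i>0$ and $k\gg0$. Ampleness depends only on the reduced scheme, and it is preserved by direct sums and by pull-back along finite morphisms, see \cite{H1}.

Up to and including Proposition \ref{main} the ground field is $K=\Fbar$. We denote by $W$ its ring of Witt vectors and by $\ell$ the length of a $W$-module. The letter $q$ stands for a power of $p$, and all upper limits are taken for $q\to\infty$. Morphisms of complexes are taken in the derived category of quasi-coherent sheaves. On a $K$-scheme, $\cF^{(q)}$ is the derived pull-back of $\cF$ under the $q$th power map. We fix a projective variety $V$ of dimension $n>0$ with a very ample line bundle $\OO(1)$.

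In the first lemma it is essential that the constants do not depend on $\cG$.

\begin{Lemma}\label{growth}
{\rm (a)} There is a constant $c_0$ such that for all coherent sheaves $\cG$ on $V$ and all $i,j$
\[
\limsup q^{-n}h^i(\cG(jq))\leq c_0|j|^n\rank\cG .
\]
{\rm (b)} Let $\cF_0,\cF_1,\dots$ be coherent sheaves on $V$ such that, for each integer $m$, all but finitely many of them are $m$-regular. Then there is a constant $c$ such that for all coherent $\cG$, all $i>0$ and all $|j|\leq n$
\[
\limsup q^{-n}\sum_{k\geq0}h^i\bigl(\cG(jq)\dt\cF_k^{(pq)}\bigr)\leq c\rank\cG .
\]
\end{Lemma}

\begin{proof}
(a) If the support of a coherent sheaf $\cF$ has dimension $\delta$, then $h^i(\cF(m))=O(|m|^\delta)$ for $|m|\to\infty$. The assertion follows, because $\cG$ contains a direct sum of $\rank\cG$ copies of some $\OO(-m_0)$ with torsion quotient.

(b) Choose $\rho\geq1$ such that $\OO_V$ is $\rho$-regular. If $\cF$ is $m$-regular, then $H^0(\cF(m))\otimes\OO(-m)\to\cF$ is surjective, and the long exact cohomology sequence shows that its kernel is $(m+\rho)$-regular. Hence each $\cF_k$ has a resolution $\dots\to\cL_{k,1}\to\cL_{k,0}$ by finite sums of line bundles $\OO(b)$. Moreover, for all but finitely many $k$ we can arrange that only twists $b>n$ occur in $\cL_{k,0},\dots,\cL_{k,n}$. We have $\OO(b)^{(pq)}=\OO(bpq)$ and
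\[
h^i\bigl(\cG(jq)\dt\cF_k^{(pq)}\bigr)\leq\sum_{l=0}^{n}h^{i+l}\bigl(\cG(jq)\otimes\cL_{k,l}^{(pq)}\bigr).
\]
If $b>n$, then $bpq+jq\geq q$. So once $q$ is so large that $\cG(m)$ has no higher cohomology for $m\geq q$, only a fixed finite set of indices $k$ contributes to the sum. To these we apply (a).
\end{proof}

For divided powers we refer to \cite[\S3]{BO}. We write $\gamma_k$ for the divided power operations and $B\langle x\rangle=B\langle x_1,\dots,x_r\rangle$ for the divided power polynomial ring over $B$. It is a free $B$-module on the monomials $\gamma_\alpha(x)=\prod_i\gamma_{\alpha_i}(x_i)$. In every $W$-algebra the ideal generated by $p$ has the divided powers $\gamma_k(pb)=(p^k/k!)\,b^k$, and all envelopes are formed compatibly with these.

\begin{Lemma}\label{presentation}
Let $B$ be a $W$-algebra, and let $g_1,\dots,g_r\in B$ be elements whose Koszul complex on $B/pB$ is acyclic. Then the divided power envelope of the ideal $(p,g_1,\dots,g_r)$ is $B\langle x\rangle/(x_1-g_1,\dots,x_r-g_r)$.
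\end{Lemma}

\begin{proof}
Set $\mathfrak a=(x_1-g_1,\dots,x_r-g_r)$, and let $J=pB\oplus B\langle x\rangle_+$, which is a divided power ideal. It suffices to show that $\gamma_k(\mathfrak a\cap J)\subset\mathfrak a$ for $k>0$. For then the divided powers pass to the quotient, and the quotient visibly has the universal property of the envelope.

Suppose that $\sum c_i(x_i-g_i)\in J$, and let $b_i\in B$ be the constant term of $c_i$. Then $\sum b_ig_i\in pB$, so that modulo $p$ the vector $(b_i)$ is a combination of Koszul relations. Thus $\mathfrak a\cap J$ is generated by the elements $c(x_i-g_i)$ with $c\in J$ and the elements $g_jx_i-g_ix_j$. For the former we have $\gamma_k(c(x_i-g_i))=\gamma_k(c)(x_i-g_i)^k\in\mathfrak a$. For the latter we note that the class of
\[
\gamma_k(cx_i+c'x_j)=\sum_{l=0}^k c^l(c')^{k-l}\gamma_l(x_i)\gamma_{k-l}(x_j)
\]
modulo $\mathfrak a$ depends only on the classes of $c$ and $c'$. Hence $\gamma_k(g_jx_i-g_ix_j)\equiv\gamma_k(x_jx_i-x_ix_j)=0$ modulo $\mathfrak a$.
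\end{proof}

Now let $X\subset\PP^M_K$ be a projective variety, and let $Y$ be a local complete intersection of codimension $r$ in $X$, with ideal $I\subset\OO_X$ and normal bundle $N$. Let $\cJ$ be the ideal of $X$ in $\PP^M_W$, and let $X_e\subset\PP^M_W$ be the subscheme defined by $\cJ^e$. For $q\geq e$ consider the ideal of $\OO_{X_e}$ generated by $p$ and the $q$th powers of all local sections of the ideal of $Y$ in $X_e$. We denote its divided power envelope by $\cD$. Since envelopes commute with localization, $\cD$ is a quasi-coherent sheaf of $\OO_{X_e}$-algebras. It vanishes outside $Y$, because $p$ is nilpotent.

\begin{Lemma}\label{envelope}
{\rm (a)} Near a point of $Y$ let $y_1,\dots,y_r\in\OO_{X_e}$ lift a regular sequence generating $I$. Then the Koszul complex of $x_1-y_1^q,\dots,x_r-y_r^q$ on $\OO_{X_e}\langle x\rangle$ is a free resolution of the $\OO_{X_e}$-module $\cD$.

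{\rm (b)} The complex $\cD\dt\OO_X$ is a sheaf. It has an exhaustive increasing filtration whose factors are the sheaves $(\Gamma^kN^*)^{(pq)}$, $k\geq0$. Here $\Gamma^kN^*$ is regarded as a sheaf on $X$.
\end{Lemma}

\begin{proof}
(a) Set $g_i=y_i^q$. Modulo $p$ the $q$th power map is additive and kills $\cJ$. So the ideal in question is $(p,g_1,\dots,g_r)$. As $X$ is smooth near $Y$, both $\OO_{X_e}$ and $\OO_{X_e}/p\OO_{X_e}$ have there finite filtrations whose factors are locally free $\OO_X$-modules. In particular Lemma \ref{presentation} applies, and it remains to see that the Koszul complex of $x-g$ on $\OO_X\langle x\rangle$ is acyclic.

In characteristic $p$ we have $\gamma_{pk+i}(x)=\gamma_{pk}(x)x^i/i!$ for $0\leq i<p$. Thus $\OO_X\langle x\rangle$ is free over $\OO_X[x]/(x_1^p,\dots,x_r^p)$ with basis $\gamma_{p\alpha}(x)$. The Koszul homology of $x-g$ on the latter ring is
\[
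\Tor^{\OO_X[x]}_*\bigl(\OO_X[x]/(x-g),\OO_X[x]/(x_1^p,\dots,x_r^p)\bigr),
\]
and this is also the Koszul homology of the regular sequence $g_1^p,\dots,g_r^p$ on $\OO_X$. This proves (a).

(b) The same computation shows that $\cD\dt\OO_X$ is a sheaf, and that it is locally free over $\OO_X/I^{[pq]}$ with basis $\gamma_{p\alpha}(g)$. By Lemma \ref{presentation} it is the envelope of $I^{[q]}$ in $\OO_X$. For local sections $h,h'$ of $I^{[q]}$ and $c$ of $\OO_X$ we have
\begin{gather*}
\gamma_{pk}(ch)=(c^p)^k\gamma_{pk}(h),\qquad
\gamma_{pi}(h)\gamma_{pj}(h)=\binom{i+j}{i}\gamma_{p(i+j)}(h),\\
\gamma_{pk}(h+h')\in\sum_{i+j=k}\gamma_{pi}(h)\gamma_{pj}(h')+\sum_{i+j=k-1}\OO_X\,\gamma_{pi}(h)\gamma_{pj}(h').
\end{gather*}
Hence the span of the $\gamma_{p\alpha}(g)$ with $|\alpha|\leq k$ is independent of the choice of the $y_i$. Furthermore, if the $y_i$ are changed by an invertible matrix, then modulo lower terms the $\gamma_{p\alpha}(g)$ with $|\alpha|=k$ are changed by the $k$th divided power of this matrix, with all entries raised to the power $pq$. So the $k$th factor is the pull-back of $\Gamma^k(I/I^2)$ under the $pq$th power map. This map is flat near $Y$, and therefore the pull-back agrees with the derived one.
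\end{proof}

\begin{Definition}\label{locus}
A nonempty closed subset $C\subset V$ is an {\em ample locus of rank $r$} if there are a morphism $f\colon V\to X$ to a projective variety and a local complete intersection $Y$ of codimension $r$ in $X$ such that $C$ is open and closed in $f^{-1}(Y)$, and the pull-back $N_C$ of the normal bundle of $Y$ to $C$ is ample.
\end{Definition}

We fix such data, together with an embedding $X\subset\PP^M_K$, and give $C$ the scheme structure induced from $f^{-1}(Y)$. A complex $\cF$ supported on $f^{-1}(Y)$ splits canonically into a summand $\cF_{[C]}$ supported on $C$ and a summand supported on the complement of $C$.

By a {\em thickening} of $V$ we mean a projective $W$-scheme $T$ with $T_{\rm red}=V$, together with an extension of $\OO(1)$ to $T$ and a $W$-morphism $T\to\PP^M_W$ extending $f$. This morphism factors through some $\tilde f\colon T\to X_e$. For $q\geq e$ we set
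\[
\cD_C=(\LL\tilde f^*\cD)_{[C]} .
\]
This complex depends on $q$, and it comes with a unit map $\OO_T\to\cD_C$. The rank of a coherent sheaf on $T$ is by definition the length of its generic stalk.

The next lemma replaces the finiteness theorem of characteristic zero.

\begin{Lemma}\label{small}
There is a constant $c$ such that for all thickenings $T$, all coherent sheaves $\cM$ on $T$, all $i>r$ and all $|j|\leq n$
\[
\limsup q^{-n}\,\ell\bigl(\Ext^i_T(\cD_C,\cM(jq))\bigr)\leq c\rank\cM .
\]
\end{Lemma}

\begin{proof}
After filtering $\cM$ by the powers of the nilradical we may assume that $\cM=\cG$ is an $\OO_V$-module. Then the group in question is $\Ext^i_V(\cD_C\dt\OO_V,\cG(jq))$. Set $\cP_k=(\LL f^*\Gamma^kN^*)_{[C]}$. This is a perfect complex on $V$. By Lemma \ref{envelope}(b), $\cD_C\dt\OO_V$ is the homotopy colimit of a sequence of perfect complexes with successive cones $\cP_k^{(pq)}$. The Ext groups of the terms of this sequence are finite-dimensional, so there is no $\varprojlim^1$-term. It follows that the length to be estimated is at most
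\[
\sum_{k\geq0}h^i\bigl(\cG(jq)\dt(\cP_k^*)^{(pq)}\bigr).
\]
The derived dual of $\Gamma^kN^*$ on $X$ is $(S^kN\otimes\det N)[-r]$. Hence the cohomology sheaves of $\cP_k^*$ are
\[
\mathcal H^{r-l}(\cP_k^*)=\mathcal T_l\otimes_{\OO_C}S^kN_C,\qquad 0\leq l\leq r,
\]
where $\mathcal T_l=\mathcal Tor_l^{\OO_X}(\det N,\OO_V)_{[C]}$ is a coherent sheaf on $C$ which does not depend on $k$. Thus the sum is bounded by
\[
\sum_{l=0}^r\sum_{k\geq0}h^{i-r+l}\bigl(\cG(jq)\dt(\mathcal T_l\otimes_{\OO_C}S^kN_C)^{(pq)}\bigr).
\]
Here $i-r+l>0$. Since $N_C$ is ample, Lemma \ref{growth}(b) applies for each $l$, and its constant involves neither $T$ nor $\cG$.
\end{proof}

We also need to know that $\cD_C$ retains jets of high order, up to a factorial.

\begin{Lemma}\label{jets}
Let $T$ be a thickening, and let $u_1,\dots,u_{n-1},v$ be sections of $\OO_T(1)$ whose only common zero is a point $y\in C$. Assume that $I\OO_{V,y}$ is contained in the ideal of $\OO_{V,y}$ which they generate. Let $t\geq1$, and let $\cQ$ be the Koszul complex of $u_1^q,\dots,u_{n-1}^q,v^{tq}$ on $T$. Then for $q\gg0$ there is a morphism $\psi\colon\cD_C\to\cQ$ whose composite with the unit map is $(t-1)!$ times the canonical map $\OO_T\to\cQ$.
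\end{Lemma}

\begin{proof}
Since $\cQ$ is supported at $y$, it suffices to construct $\psi$ over $B=\OO_{T,y}$. We trivialize $\OO(1)$ at $y$ and set $h_0=v^q$ and $h_l=u_l^q$ for $l\geq1$. By Lemma \ref{envelope}(a), the stalk of $\cD_C$ is the Koszul complex of $x-g$ on $B\langle x\rangle$, where $g_i$ is the image of $y_i^q$.

Modulo the nilradical, the image of $y_i$ lies in $(u_1,\dots,u_{n-1},v)$. For $q\gg0$ we may therefore write $g_i=pb_i+\sum_lc_{il}h_l$. The homomorphism of divided power rings
\[
B\langle x_1,\dots,x_r\rangle\to B\langle x'_0,\dots,x'_{n-1}\rangle,\qquad x_i\mapsto pb_i+\sum_lc_{il}x'_l,
\]
sends $x_i-g_i$ to $\sum_lc_{il}(x'_l-h_l)$. So it extends to a map from the Koszul complex of $x-g$ to that of $x'-h$. The latter is the tensor product over $B$ of the $n$ complexes $B\langle x'_l\rangle\xrightarrow{x_l'-h_l}B\langle x'_l\rangle$.

For a single variable $x'$ and an element $h\in B$ we define a $B$-linear chain map
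\[
\bigl(B\langle x'\rangle\xrightarrow{\ x'-h\ }B\langle x'\rangle\bigr)\longrightarrow\bigl(B\xrightarrow{\ h^t\ }B\bigr)
\]
as follows. On the right hand term, $\gamma_j(x')$ is sent to $\frac{(t-1)!}{j!}h^j$ for $j<t$, and to $0$ for $j\geq t$. On the left hand term, $\gamma_{t-1}(x')$ is sent to $-1$, and all other $\gamma_j(x')$ to $0$. This is a chain map because $x'\gamma_j(x')=(j+1)\gamma_{j+1}(x')$. We use it for $l=0$, and with $1$ in place of $t$ for $l\geq1$. The tensor product of these maps has target $\cQ_y$ and sends $1$ to $(t-1)!$.
\end{proof}

The following lemma is the reason for working over $\Fbar$.

\begin{Lemma}\label{parameters}
Let $n\geq2$, and let $y\neq z$ be closed points of $V$. After replacing $\OO(1)$ by a power, there are sections $u_1,\dots,u_{n-1},v,w$ of $\OO(1)$ such that $y$ is the only common zero of $u_1,\dots,u_{n-1},v$, and $z$ is the only common zero of $u_1,\dots,u_{n-1},w$.
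\end{Lemma}

\begin{proof}
The sections of $\OO(3)$ which vanish at $y$ and $z$ define an immersion of $V\setminus\{y,z\}$. By Bertini's theorem \cite[\S6]{J}, the zero set of $n-1$ general such sections is irreducible of dimension one outside $\{y,z\}$. As it has no isolated points, it is an irreducible curve $\Gamma$ through $y$ and $z$. We give $\Gamma$ its reduced structure.

There are effective Cartier divisors on $\Gamma$ with support $\{y\}$ and $\{z\}$. The line bundles of degree zero on $\Gamma$ are the points of an algebraic group over $\Fbar$, and so they have finite order. Hence, for a suitable $d$ divisible by $3$, the bundle $\OO_\Gamma(d)$ has a section vanishing only at $y$ and a section vanishing only at $z$. After passing to powers we may assume that they extend to sections $v$ and $w$ on $V$. For the $u_i$ we take the $(d/3)$th powers of the equations of $\Gamma$.
\end{proof}

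\begin{Proposition}\label{main}
Let $C$ and $C'$ be ample loci in $V$ of ranks $r$ and $s$ with $r+s\leq n$. Then $C\cap C'\neq\emptyset$.
\end{Proposition}

\begin{proof}
An ample locus of rank $0$ is all of $V$, so we may assume $r,s\geq1$. Suppose that $C\cap C'=\emptyset$. Choose closed points $y\in C$ and $z\in C'$, and choose $\OO(1)$ and $u=(u_1,\dots,u_{n-1})$, $v$, $w$ as in Lemma \ref{parameters}. Let $(f,X,Y)$ and $(f',X',Y')$ be the data defining $C$ and $C'$. Replacing the ideal of $Y$ by a Frobenius power replaces $N_C$, on the reduced scheme, by a Frobenius pull-back, which is again ample. The same holds for $Y'$. We may therefore assume that the hypothesis of Lemma \ref{jets} holds for $(C,y,u,v)$ and for $(C',z,u,w)$.

Let $t>n$ be an integer, let $\lambda=(t-1)!$, and let $b$ be the $p$-adic valuation of $\lambda$. Let $a>2b$. We shall prove that
\begin{equation}\label{goal}
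(a-2b)(t-n)\leq ca
\end{equation}
with a constant $c$ which depends neither on $a$ nor on $t$. For $a\to\infty$ this gives $t-n\leq c$ for all $t$, which is absurd.

\medskip
{\em The thickening.} The complete linear system of $\OO(1)$ and the morphisms $f$ and $f'$ embed $V$ into a product $\Pi$ of three projective spaces over $W$. The local ring $O$ of $\Pi$ at the generic point $\eta$ of $V$ has a regular system of parameters of the form $p,\xi_1,\dots,\xi_\nu$. Let $T\subset\Pi$ be the scheme-theoretic closure of $\Spec O/(p^a,\xi_1,\dots,\xi_\nu)$. Then $T$ is a thickening of $V$ for both $f$ and $f'$, and it is a scheme over $W_a=W/p^aW$. The ring $\OO_{T,\eta}$ has length $a$, and $p^{a-1}\neq0$ in it.

The sections $u,v,w$ are linear forms on the first factor of $\Pi$, so they lift to $T$. They have no common zero, and thus they define a finite surjective morphism $\pi\colon T\to\PP=\PP^n_{W_a}$. The generic local ring of $\PP$ is Artinian with maximal ideal $(p)$, and it is self-injective. Its map to $\OO_{T,\eta}$ is injective, hence split. Since $\mathcal Hom(\pi_*\OO_T,\OO_\PP)(d)$ is globally generated for large $d$, there is a homomorphism $\pi_*\OO_T\to\OO_\PP(d)$ which sends $1$ to a form $h$ that is nonzero modulo $p$. We set $\cM=\OO_T(-d-n-1)$ and obtain a linear map
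\[
\tau\colon H^n(T,\cM)\longrightarrow H^n(\PP,\OO_\PP(-n-1))=W_a
\]
such that $\tau\circ\pi^*$ is multiplication by $h$. From now on $T$, $d$ and $h$ are fixed, and $q$ is large.

\medskip
{\em The pairing.} We complete the unit map of $C'$ to a triangle
\[
\cE\longrightarrow\OO_T\longrightarrow\cD_{C'}\longrightarrow\cE[1].
\]
For a bounded complex $\cP$ of vector bundles on $T$ we set
\[
A(\cP)=\Hom(\cE,\cP),\qquad B(\cP)=\Hom(\cP\otimes\cD_C,\cM[n]).
\]
On $U=T\setminus C'$ the map $\cE\to\OO_T$ is an isomorphism. So $\alpha\in A(\cP)$ restricts to an element of $H^0(U,\cP)$, and by means of the unit map of $C$ it gives an element
\[
\bar\alpha\in H^0(U,\cP\otimes\cD_C)=H^0(T,\cP\otimes\cD_C).
\]
The equality holds because $C\subset U$. The pairing $(\alpha,\beta)\mapsto\tau(\beta(\bar\alpha))$ now defines a map
\[
\Psi_\cP\colon A(\cP)\longrightarrow B(\cP)^\vee=\Hom_W(B(\cP),W_a),
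\]
which is natural in $\cP$. Let $\cK$ be the Koszul complex of $u_1^q,\dots,u_{n-1}^q$ on $T$. Its term in homological degree $j$ is a sum of $\binom{n-1}{j}$ copies of $\OO_T(-jq)$. We estimate the image of $\Psi_\cK$ from both sides.

\medskip
{\em The upper bound.} Let $\cK'\subset\cK$ be the subcomplex formed by the terms of homological degree $j<s$, and let $\cK''=\cK/\cK'$. The sequence $A(\cK')\to A(\cK)\to A(\cK'')$ is exact, and by naturality the composite of the first map with $\Psi_\cK$ factors through $B(\cK')^\vee$. Hence
\[
\ell(\im\Psi_\cK)\leq\ell(A(\cK''))+\ell(B(\cK')).
\]
Filtering $\cK'$ and $\cK''$ by their terms and using the triangle above, we obtain
\begin{align*}
\ell(A(\cK''))&\leq\sum_{j=s}^{n-1}\binom{n-1}{j}\Bigl(\ell\bigl(H^j(\OO_T(-jq))\bigr)+\ell\bigl(\Ext^{j+1}_T(\cD_{C'},\OO_T(-jq))\bigr)\Bigr),\\
\ell(B(\cK'))&\leq\sum_{j=0}^{s-1}\binom{n-1}{j}\,\ell\bigl(\Ext^{n-j}_T(\cD_C,\cM(jq))\bigr).
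\end{align*}
In the first sum $j+1>s$. In the second sum $n-j>n-s\geq r$; this is where the assumption on the ranks is used. Both $\OO_T$ and $\cM$ have rank $a$. So Lemma \ref{small}, and Lemma \ref{growth}(a) applied to the factors of a filtration of $\OO_T$, yield
\begin{equation}\label{upper}
\limsup q^{-n}\,\ell(\im\Psi_\cK)\leq ca,
\end{equation}
where $c$ is independent of $a$ and $t$.

\medskip
{\em The lower bound.} Let $\cQ$ and $\cQ'$ be the Koszul complexes of $(u^q,v^{tq})$ and $(u^q,w^{tq})$. Let $\psi\colon\cD_C\to\cQ$ and $\psi'\colon\cD_{C'}\to\cQ'$ be the morphisms of Lemma \ref{jets}. The complex $\cQ'$ is the cone of $w^{tq}\colon\cK(-tq)\to\cK$. Denote by $\iota$ the composite $\cE\to\OO_T\to\cK$. The composite of $\lambda\iota$ with $\cK\to\cQ'$ equals
\[
\cE\to\OO_T\to\cD_{C'}\xrightarrow{\ \psi'\ }\cQ',
\]
which is zero. Hence there is $\varepsilon\colon\cE\to\cK(-tq)$ with $w^{tq}\varepsilon=\lambda\iota$. For each form $\varphi\in W_a[u,v,w]$ of degree $tq$ we put
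\[
\alpha_\varphi=\varphi\,\varepsilon\in A(\cK).
\]
Near $y$ the section $w$ is invertible, and there $\alpha_\varphi$ is given by the function $\lambda\varphi/w^{tq}$.

The multiplication in the Koszul algebra $\cQ$ gives a morphism
\[
\mu\colon\cK\otimes\cD_C\xrightarrow{1\otimes\psi}\cK\otimes\cQ\longrightarrow\cQ .
\]
Since $\cQ$ is supported at $y$, the element $\mu(\bar\alpha_\varphi)\in H^0(T,\cQ)$ is the class of the function $\lambda^2\varphi/w^{tq}$.

Let $\Delta\subset\PP$ be the subscheme defined by $u^q$ and $v^{tq}$. Then $\cQ=\LL\pi^*\OO_\Delta$. Setting $w=1$, we identify $H^0(\OO_\Delta)$ and $H^0(\OO_\Delta(d))$ with the free $W_a$-module
\[
\Lambda=W_a[u,v]/(u_1^q,\dots,u_{n-1}^q,v^{tq}).
\]
Each $\theta\in\Hom_\PP(\OO_\Delta(d),\OO_\PP(-n-1)[n])$ defines an element
\[
\beta_\theta=\LL\pi^*(\theta(-d))\circ\mu\in B(\cK).
\]
As $\mu(\bar\alpha_\varphi)$ is the pull-back of $\lambda^2\varphi\in\Lambda$, and as $\tau\circ\pi^*$ is multiplication by $h$, we get
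\[
\tau(\beta_\theta(\bar\alpha_\varphi))=\theta(\lambda^2h\varphi).
\]
By Serre duality on $\PP$, the $\theta$ induce all linear forms $\Lambda\to W_a$. Therefore $\Psi_\cK(\alpha_\varphi)=0$ implies $\lambda^2h\varphi=0$ in $\Lambda$. It follows that $\ell(\im\Psi_\cK)$ is at least the length of the submodule of $\Lambda$ spanned by all $\lambda^2h\varphi$.

Consider the monomials $u_1^{i_1}\cdots u_{n-1}^{i_{n-1}}v^i$ with all $i_l<q-d$ and $i<(t-n)q$. They have degree at most $tq$, so they occur among the $\varphi$. Fix a monomial order on $K[u,v]$, and let $h_0$ be the leading monomial of $h$ modulo $p$. It has degree at most $d$. So the product of $h_0$ with any of our monomials lies outside the monomial ideal $(u_1^q,\dots,u_{n-1}^q,v^{tq})$. Hence the products of $h$ with these monomials are linearly independent in $\Lambda/p\Lambda$, and they span a free $W_a$-submodule of $\Lambda$. Multiplying by $\lambda^2$ we find
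\begin{equation}\label{lower}
\ell(\im\Psi_\cK)\geq(a-2b)(t-n)\,q\,(q-d)^{n-1}.
\end{equation}
Now (\ref{upper}) and (\ref{lower}) give (\ref{goal}).
\end{proof}

We can now deduce the theorem stated in the introduction.

\begin{proof}[Proof of the Theorem]
In the Stein factorization $V\to V'\to X$ the first map is surjective with connected fibres. So the $C_i$ are the preimages of connected components of the preimages of the $Y_i$ in $V'$. We may thus assume that $f$ is finite and $\dim V\geq r_1+\dots+r_m$. We prove the assertion for arbitrary nonempty open and closed subschemes $C_i\subset f^{-1}(Y_i)$.

Suppose that their intersection is empty. All the data are defined over a finitely generated subring of $K$. After localizing this ring, every geometric fibre has the following properties, see \cite[\S\S8, 9, 17, 19]{EGA}: $V$ and $X$ are projective varieties of the given dimensions, $f$ is finite, the $Y_i$ are local complete intersections of codimension $r_i$ with ample normal bundles, and the $C_i$ are nonempty with empty intersection. Specializing at a closed point, we may assume that $K=\Fbar$.

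We proceed by induction on $m$, the case $m=1$ being trivial. By induction $C=C_1\cap\dots\cap C_{m-1}$ is nonempty. It is open and closed in the preimage of $Y_1\times\dots\times Y_{m-1}$ under $(f,\dots,f)\colon V\to X^{m-1}$. The normal bundle of this product pulls back to the direct sum of the pull-backs to $C$ of the normal bundles of the $Y_i$. This sum is ample because $f$ is finite. Thus $C$ is an ample locus of rank $r_1+\dots+r_{m-1}$, and $C_m$ is one of rank $r_m$. By Proposition \ref{main} they meet, a contradiction.
\end{proof}

\begin{Corollary}\label{zero}
The Theorem also holds over algebraically closed fields of characteristic zero.
\end{Corollary}

\begin{proof}
The closed points of any finitely generated ring have finite residue fields. So the preceding reduction to $\Fbar$ applies without change.
\end{proof}

\section{Some applications}

In this section $K$ is an algebraically closed field of characteristic $p>0$. By Corollary \ref{zero}, the corollaries below hold in characteristic zero as well. We begin with Hartshorne's conjecture in a numerical form.

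\begin{Corollary}\label{hartshorne}
Let $X$ be a smooth projective variety of dimension $n$, and let $Y$ and $Z$ be local complete intersections in $X$ of codimensions $r$ and $s$ with ample normal bundles. If $r+s\leq n$, then $Y\cap Z\neq\emptyset$, and for every ample divisor $H$
\[
\deg\bigl(H^{n-r-s}\cdot Y\cdot Z\bigr)>0 .
\]
\end{Corollary}

\begin{proof}
The first assertion is the Theorem for $V=X$. By \cite[Theorem 1]{FL}, if $Y$ has ample normal bundle and meets a subvariety $Z'$ of dimension at least $r$, then $Y\cdot Z'$ has positive degree. So every irreducible component of $Z$ contributes a nonnegative number, and at least one contributes a positive number.
\end{proof}

In a regular ring the minimal primes of a sum of two prime ideals have height at most the sum of their heights. This fails at the vertex of a cone, as the ideals $(x_1,x_2)$ and $(x_3,x_4)$ of $K[x_1,\dots,x_4]/(x_1x_4-x_2x_3)$ show. Ampleness restores the inequality, however singular the vertex is.

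\begin{Corollary}\label{height}
Let $R$ be a standard graded domain over $K$. Let $P$ and $Q$ be graded ideals which define local complete intersections in $\Proj R$ of codimensions $r$ and $s$ with ample normal bundles. Then every minimal prime of $P+Q$ has height at most $r+s$.
\end{Corollary}

\begin{proof}
At a point of $\Proj R$ the ideal $P+Q$ is generated by $r+s$ elements. This settles the minimal primes other than the graded maximal ideal $R_+$. If $R_+$ is minimal over $P+Q$, then the two subschemes are disjoint, and the Theorem gives $r+s\geq\dim\Proj R+1=\dim R$.
\end{proof}

Next we have a connectedness theorem in the style of Fulton and Hansen \cite{FH}, valid in any ambient variety.

\begin{Corollary}\label{connected}
Let $Y$ be a local complete intersection of codimension $r$ with ample normal bundle in a projective variety $X$. Let $f\colon V\to X$ be a morphism from a projective variety with $\dim f(V)\geq2r$. Then $f^{-1}(Y)$ is connected or empty.
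\end{Corollary}

\begin{proof}
By the Theorem for $Y_1=Y_2=Y$, any two connected components of $f^{-1}(Y)$ meet.
\end{proof}

The union of two disjoint linear spaces of codimension $r$ in $\PP^{2r-1}$ shows that $2r$ cannot be replaced by a smaller number.

Let $\hat X$ be the formal completion of $X$ along $Y$, and let $K(\hat X)$ be its ring of formal rational functions. One says that $Y$ is {\em G2} if $K(\hat X)$ is a finite field extension of $K(X)$, and that $Y$ is {\em G3} if $K(\hat X)=K(X)$.

\begin{Corollary}\label{formal}
Let $X$ be a smooth projective variety of positive dimension, and let $Y$ be a local complete intersection in $X$ with ample normal bundle such that $2\dim Y\geq\dim X$. Then:
\begin{enumerate}
\item[(a)] $Y$ is connected, and $\pi_1^{\text{\rm\'et}}(Y)\to\pi_1^{\text{\rm\'et}}(X)$ is surjective;
\item[(b)] $Y$ is G3 in $X$.
\end{enumerate}
\end{Corollary}

\begin{proof}
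By Corollary \ref{connected}, the preimage of $Y$ in every variety which is finite and surjective over $X$ is connected. Applied to the connected \'etale covers of $X$, this gives (a). By Stein factorization the same is true for proper surjective morphisms. A theorem of B\u adescu and Schneider \cite[Chapter 9]{B} says that under this condition $K(X)$ is algebraically closed in $K(\hat X)$. On the other hand, a connected local complete intersection of positive dimension with ample normal bundle is G2 by \cite[Theorem 6.7]{H2}. This proves (b).
\end{proof}

Finally we show that ordinary local cohomology could not have been used in Lemma \ref{small}.

\begin{Remark}\label{failure}
For large $d$ there are ample bundles $N$ of rank two on $Y=\PP^2_{\mathbb C}$ with a presentation
\[
0\to\OO(-d)^2\to\OO(-1)^4\to N\to0,
\]
see \cite{G} and \cite{FL}. By reduction they exist in all large characteristics $p$. Let $X$ be the projective completion of the total space of $N$, and identify $Y$ with the zero section. Then
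\[
H^3_Y(X,\OO_X)=\bigoplus_{k\geq0}H^1(Y,\Gamma^kN\otimes\det N).
\]
The $k$th summand is dual to $H^1(Y,S^kN^*\otimes\cL)$, where $\cL=\omega_Y\otimes\det N^*$. For a power $q$ of $p$ there is an exact sequence
\[
0\to (N^*)^{(q)}\to S^qN^*\to\Gamma^{q-2}N^*\otimes\det N^*\to0 .
\]
For $q\gg0$ the last term tensored with $\cL$ has no sections, by ampleness and Serre duality. So $H^1((N^*)^{(q)}\otimes\cL)$ injects into $H^1(S^qN^*\otimes\cL)$. Its dimension is at least $2h^0(\cL(dq))-4h^0(\cL(q))$, which is positive for $q\gg0$. Hence $H^3_Y(X,\OO_X)$ is infinite-dimensional, although $Y$ has codimension two and ample normal bundle.
\end{Remark}

\end{document}
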